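\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\op}{{\rm op}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{On rich translations in grids, and the Baum--Connes conjecture
for uniform lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

For a finitely supported function $f$ on a countable group $\Gamma$, let
$\|f\|_\op$ be the norm of the operator $\phi \mapsto f * \phi$ on
$\ell^2(\Gamma)$. One always has $\|f\|_\op \geq \|f\|_2$. Haagerup
\cite{haagerup} discovered that on a free group this can nearly be
reversed:

\begin{theorem}
If $\Gamma$ is a finitely generated free group, and $f$ is supported on
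words of length at most $R$, then $\|f\|_\op \leq (R+1)^{3/2} \|f\|_2$.
\end{theorem}

Inequalities of this kind are central to Lafforgue's work \cite{lafforgue}
on the Baum--Connes conjecture \cite{BCH}. Let $C^*_r\Gamma$ be the
completion of the group algebra $\C\Gamma$ in the norm $\|\cdot\|_\op$.
The conjecture for $\Gamma$ says that the assembly map
$$
\mu\ :\ K^\Gamma_*(\underline{E}\Gamma)\ \longrightarrow\ K_*(C^*_r\Gamma)
$$
is an isomorphism. For discrete subgroups of real and $p$-adic semisimple
groups, $\mu$ is injective by work of Kasparov and Skandalis
\cite{kasparov, KS}. Surjectivity is much harder for lattices of higher
rank, whose property (T) puts them beyond the theorem of Higson and
Kasparov \cite{HK}. Lafforgue proved it for those lattices that have the
following property, studied by Jolissaint \cite{jolissaint}. Here $|g|$ is
a length function on $\Gamma$.
\bigskip

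\noindent {\bf Rapid decay.} There is a polynomial $P$ such that
$\|f\|_\op \leq P(R) \|f\|_2$ whenever $f$ is supported on
$\{g : |g| \leq R\}$.
\bigskip

Rapid decay holds for hyperbolic groups \cite{harpe}, and hence for
uniform (that is, cocompact) lattices of rank one. In higher rank it was
proved by Ramagge, Robertson and Steger \cite{RRS} for uniform lattices of
$\tilde A_2$ buildings, and by Lafforgue \cite{lafforgue_rd} for those of
$SL_3(\R)$ and $SL_3(\C)$. Chatterji \cite{chatterji} added
$SL_3({\mathbb H})$, $E_{6(-26)}$, and products of these Lie groups with
one another and with groups of rank one. For general uniform lattices there
are bounds for radial functions \cite{perrone}; for arbitrary $f$, the
Cauchy--Schwarz inequality gives a factor $e^{CR}$ in place of $P(R)$.

The passage to $K$-theory involves only spectral radii, and so it survives
a considerable weakening of the hypothesis. We take the name for the
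weaker property from \cite{KPT}.
\bigskip

\noindent {\bf Subexponential decay.} For every $\eps > 0$ and all large
$R$, we have $\|f\|_\op \leq e^{\eps R} \|f\|_2$ whenever $f$ is supported
on $\{g : |g| \leq R\}$.
\bigskip

We show that every uniform lattice has this property, and obtain the
following.

\begin{theorem} \label{main_theorem}
The Baum--Connes conjecture holds for each of the following groups, and
for all of their subgroups.
\bigskip

$\bullet$ Uniform lattices in $G_1 \times \cdots \times G_k$, where each
$G_i$ is either a connected semisimple real Lie group with finite centre,
or the group of points of a semisimple algebraic group over a
non-archimedean local field.
\smallskip

$\bullet$ Discrete subgroups of $GL_d(F)$, where $F$ is a finite extension
of $\Q_p$.
\smallskip

$\bullet$ Finitely generated subgroups of $GL_d(\overline{\Q})$ that
contain no unipotent element other than the identity.
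\end{theorem}

To our knowledge, both the conjecture and subexponential decay were open
already for uniform lattices in $Sp_4(\R)$, and in $SL_d(\R)$ and
$SL_d(\Q_p)$ with $d \geq 4$; see the surveys \cite{GJV, chatterji_survey}.
By a standard consequence of the surjectivity of $\mu$ \cite{valette},
the torsion-free groups in Theorem \ref{main_theorem} also satisfy the
Kadison--Kaplansky conjecture: the only idempotents in $C^*_r\Gamma$ are
$0$ and $1$.

The three families have one geometric feature in common. Call an isometric
action of $\Gamma$ on a metric space $X$ {\it admissible} if the following
hold.
\bigskip

$\bullet$ $X$ is a proper CAT(0) space, and its full isometry group acts
cocompactly.
\smallskip

$\bullet$ $X$ has finite Nagata dimension at large scales. That is, there
are constants $c, K \geq 1$ such that for each $s \geq 1$ we can cover $X$
by sets of diameter at most $cs$, in such a way that every set of diameter
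at most $s$ meets at most $K$ of them.
\smallskip

$\bullet$ There are $\eps_0 > 0$ and $M_0$ such that, for each $z \in X$,
at most $M_0$ elements $g \in \Gamma$ satisfy $d(z,gz) \leq \eps_0$.
\bigskip

\noindent The last condition holds for every proper cocompact action, and
it passes to subgroups. We fix a base point $o \in X$ and put
$|g| = d(o,go)$.

\begin{theorem} \label{decay_theorem}
Suppose that $\Gamma$ has an admissible action. Then there is a constant
$C$ such that, for all $R \geq 16$ and all $f$ supported on
$\{g : |g| \leq R\}$,
\begin{equation} \label{decay}
\|f\|_\op\ \leq\ \exp \left( C R \sqrt{\frac{\log\log R}{\log R}} \right)
\|f\|_2.
\end{equation}
Moreover, $\Gamma$ satisfies the Baum--Connes conjecture.
\end{theorem}

Inequality (\ref{decay}) is a weak form of a conjecture of Valette
\cite{valette}.
\bigskip

\noindent {\bf Valette's Conjecture.} A group that acts properly,
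cocompactly and isometrically on a Riemannian symmetric space or an affine
building has rapid decay.
\bigskip

We do not prove this conjecture, since the factor in (\ref{decay}) is far
from polynomial. Theorem \ref{main_theorem} contains its principal
intended application.

\subsection{Remarks}

The proof is similar in spirit to the work of Borenstein and Croot
\cite{BC} on lines that are rich in a grid $A \times A$. They compose rich
lines, use the Cauchy--Schwarz inequality to see that many compositions
are still rich, and compare the outcome with an a priori bound on how many
there can be. A stopping argument singles out a stage of the iteration at
which the comparison yields structure.

To see the analogy, replace the lines by the graphs $y = xg$ of translations, and the grid
by $S \times S$, where $S$ is a ball in $\Gamma$. If $\|f\|_\op$ is large,
then the translations in the support of $f$ are rich in such a grid. Their
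compositions then meet the grid so often that, by an a priori bound, many
of them must do so at a great many points. Convexity, which takes the
place of the sum-product estimate in \cite{BC}, shows that such
compositions fit into a smaller grid. A stopping argument supplies a
radius at which the smaller grids are too poor to hold them.

The theorem concerns the conjecture without coefficients, and it does not
cover $SL_3(\Z)$. Indeed, (\ref{decay}) is false for the action of that
group on its symmetric space. A cyclic unipotent subgroup has
exponentially many elements with $|g| \leq R$, and
$\|f\|_\op = \|f\|_1$ for every $f \geq 0$ supported on it.

\section{Proof of the main theorem}

We prove (\ref{decay}) in subsections \ref{grid_subsection} to
\ref{radius_subsection}, and the rest of Theorem \ref{decay_theorem} in
subsection \ref{k_subsection}. In subsection \ref{example_subsection} we
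check that the groups of Theorem \ref{main_theorem} have admissible
actions.

Fix an admissible action. Implied constants depend only on this action.
Replacing $f(g)$ by $|f(g)| + |f(g^{-1})|$ does not decrease
$\|f\|_\op$, and at most doubles $\|f\|_2$. So in proving (\ref{decay})
we may assume that $f$ is nonzero, nonnegative and symmetric. Let $T$ be
the self-adjoint operator on $\ell^2(\Gamma)$ with matrix
$$
T(x,y)\ =\ f(x^{-1}y),
$$
and let $N = \|T\|$. Conjugating by the inversion $x \mapsto x^{-1}$ turns
$T$ into left convolution by $f$, so $N = \|f\|_\op$.

\subsection{Finding a grid in which the translations are rich}
\label{grid_subsection}

We start with two counting bounds.

\begin{lemma} \label{count_lemma}
There is a constant $C_0 \geq 1$ such that the following hold for all
$z,z' \in X$ and $r \geq 0$.
\smallskip

{\rm (a)} The closed ball of radius $r$ about $z$ can be covered by at
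most $e^{C_0(r+1)}$ closed balls of radius $1$.
\smallskip

{\rm (b)} At most $e^{C_0(r+1)}$ elements $g \in \Gamma$ satisfy
$d(gz,z') \leq r$.
\end{lemma}

\noindent {\bf Proof of the Lemma.} Since $X$ is proper and has a
cocompact isometry group, there is an integer $Q$ such that every ball of
radius $2$ is covered by $Q$ balls of radius $\min(1,\eps_0/2)$. Since $X$
is geodesic, a cover of a ball of radius $j$ by unit balls becomes a cover
of the concentric ball of radius $j+1$ when the radii are doubled. By
induction, a ball of integer radius $j \geq 1$ is covered by $Q^{j-1}$
unit balls. This gives (a).

It also shows that such a ball is covered by $Q^j$ balls of radius
$\eps_0/2$. If $gz$ and $g'z$ lie in the same one of these, then
$d(z,g^{-1}g'z) \leq \eps_0$. So each of them contains $gz$ for at most
$M_0$ elements $g$, and (b) follows.
\hfill $\blacksquare$
\bigskip

For $z \in X$ and $r \geq 0$ put
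$$
S(z,r)\ :=\ \{ x \in \Gamma\ :\ d(z,xo) \leq r \},
$$
so that $|S(z,r)| \leq e^{C_0(r+1)}$. For $S \subseteq \Gamma$, let $T_S$
be the restriction of the matrix $T$ to $S \times S$. This matrix records
the points at which the graphs $y = xg$ meet the grid $S \times S$, the
graph of $g$ having weight $f(g)$. We measure richness at radius $r$ by
$$
\lambda(r)\ :=\ \sup_{z \in X} \| T_{S(z,r)} \|,
$$
where an empty matrix has norm $0$. The function $\lambda$ is
nondecreasing and at most $N$. The sets $S(z,0)$ have at most $e^{C_0}$
elements, so
\begin{equation} \label{lambda0}
\lambda(0)\ \leq\ e^{C_0} \max f\ \leq\ e^{C_0} \|f\|_2.
\end{equation}

The next lemma is a form of operator norm localization \cite{CTWY}. It is
our only use of the Nagata dimension.

\begin{lemma} \label{local_lemma}
Let $\rho = (2c+1)R$. Then $\lambda(\rho) \geq N/K$.
\end{lemma}

\noindent {\bf Proof of the Lemma.} Take a cover $\{U_i\}$ of $X$ by
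nonempty sets, as in the definition of admissibility, with $s = 2R$. Let
$V_i$ be the set of $x \in \Gamma$ for which the closed ball of radius $R$
about $xo$ meets $U_i$. Then:
\bigskip

$\bullet$ each $x \in \Gamma$ lies in at most $K$ of the $V_i$;

$\bullet$ $V_i \subseteq S(z,\rho)$ for any $z \in U_i$; and,

$\bullet$ if $T(x,y) \neq 0$, then some $V_i$ contains both $x$ and $y$.
\bigskip

\noindent For the last point, note that $d(xo,yo) = |x^{-1}y| \leq R$, and
choose $i$ with $xo \in U_i$. Hence every nonnegative
$\phi \in \ell^2(\Gamma)$ satisfies
$$
\langle T\phi,\phi \rangle\ \leq\
\sum_i \sum_{x,y \in V_i} T(x,y)\phi(x)\phi(y)\ \leq\
\lambda(\rho) \sum_i \|\phi 1_{V_i}\|_2^2\ \leq\
K \lambda(\rho) \|\phi\|_2^2.
$$
As $T$ is self-adjoint with nonnegative entries, $N$ is the supremum of
the left side over nonnegative unit vectors $\phi$.
\hfill $\blacksquare$

\subsection{Composing the translations}

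Let $m \geq 2$ be an even integer. By a {\it closed word} we mean a
sequence
$$
w\ =\ (g_1,\ldots,g_m)\ \in\ \Gamma^m, \qquad g_1 \cdots g_m\ =\ 1.
$$
Its {\it weight} is $f(w) := f(g_1)\cdots f(g_m)$, and its partial
products are $w_0 = 1$ and $w_i = g_1 \cdots g_i$. For a finite set
$S \subseteq \Gamma$, let
$$
n_S(w)\ :=\ |\{ x \in \Gamma\ :\ xw_i \in S {\rm\ for\ all\ }
0 \leq i \leq m \}|.
$$
This counts the points at which the translations $g_1,\ldots,g_m$ can be
composed without leaving the grid $S \times S$.

Expanding the trace of $T_S^m$ gives $\sum_w f(w) n_S(w)$. Since $T_S$ is
symmetric and $m$ is even, this trace is at least $\|T_S\|^m$. Thus
richness survives composition:
\begin{equation} \label{lower}
\sum_w f(w)\, n_S(w)\ \geq\ \|T_S\|^m.
\end{equation}

On the other hand, the total weight of the closed words is limited. If
$\delta_1$ is the unit vector at the identity, then
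$\|T\delta_1\|_2 = \|f\|_2$, and so
\begin{equation} \label{cap}
\sum_w f(w)\ =\ \langle T^{m-2} T\delta_1,\ T\delta_1 \rangle\ \leq\
N^{m-2} \|f\|_2^2.
\end{equation}

The point is that two of the factors in (\ref{cap}) are $\|f\|_2$ rather
than $N$. If $\|T_S\|^m$ is close to $N^m$, then the weighted average of
$n_S(w)$ must be at least about $N^2/\|f\|_2^2$, which is the quantity we
wish to bound.

\subsection{A shrinking lemma}

We now show that a word which fits into a ball in many ways also fits into
a smaller ball. We use the CAT(0) inequality \cite{BH}: if $y$ is the
midpoint of $u$ and $u'$, then for all $v \in X$,
\begin{equation} \label{cat0}
d(y,v)^2\ \leq\ \tfrac12 d(u,v)^2 + \tfrac12 d(u',v)^2 -
\tfrac14 d(u,u')^2.
\end{equation}

\begin{lemma} \label{shrink_lemma}
Let $r,s > 0$ and $S = S(z,r)$. If $n_S(w) > e^{C_0(s+1)}$, then there is
a point $y \in X$ with
$$
d(y,w_i o)\ \leq\ r - \frac{s^2}{8r} \qquad (0 \leq i \leq m).
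$$
\end{lemma}

\noindent {\bf Proof of the Lemma.} An element $x$ is counted by $n_S(w)$
exactly when
$$
d(x^{-1}z,\ w_i o)\ \leq\ r \qquad (0 \leq i \leq m).
$$
Fix one such $x$. By Lemma \ref{count_lemma}(b), at most $e^{C_0(s+1)}$
elements $x'$ have $d(x'^{-1}z, x^{-1}z) \leq s$. So some $x'$ counted by
$n_S(w)$ has $d(x'^{-1}z, x^{-1}z) > s$; in particular, $s < 2r$. Let $y$
be the midpoint of $x^{-1}z$ and $x'^{-1}z$. By (\ref{cat0}),
$$
d(y,w_i o)^2\ \leq\ r^2 - \frac{s^2}{4}\ \leq\
\left( r - \frac{s^2}{8r} \right)^2
$$
for every $i$, and $r - s^2/(8r) > 0$.
\hfill $\blacksquare$
\bigskip

Together with (\ref{lower}) and (\ref{cap}), this relates the richness at
two different radii.
\bigskip

\noindent {\bf Claim 1.} Let $r,s > 0$ and $r' \geq 0$ satisfy
$r' \geq r - s^2/(8r) + 1$. Then for every even $m \geq 2$,
\begin{equation} \label{key}
\lambda(r)^m\ \leq\ e^{C_0(s+1)} N^{m-2} \|f\|_2^2\ +\
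e^{2C_0(r+1)} \lambda(r')^m.
\end{equation}

\noindent {\bf Proof of the claim.} Fix $S = S(z,r)$. Call a closed word
{\it rich} if $n_S(w) > e^{C_0(s+1)}$. By (\ref{cap}), the words that are
not rich contribute at most $e^{C_0(s+1)} N^{m-2}\|f\|_2^2$ to the sum in
(\ref{lower}).

By Lemma \ref{count_lemma}(a), there is a set $Y$ of at most
$e^{C_0(r+1)}$ points such that every point within $r$ of $o$ is within
$1$ of a point of $Y$. Let $w$ be rich, and let $y$ be given by Lemma
\ref{shrink_lemma}. Since $w_0 = 1$, we have $d(y,o) \leq r$. So there is
a point $y' \in Y$ with
$$
w_0,\ldots,w_m\ \in\ S(y',r').
$$
For a fixed $y'$, the closed words with this property have total weight
equal to the diagonal entry of $T_{S(y',r')}^m$ at the identity, or to
zero if $1 \notin S(y',r')$. This is at most $\lambda(r')^m$. Therefore
the rich words have total weight at most $e^{C_0(r+1)}\lambda(r')^m$.

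Every word has $n_S(w) \leq |S| \leq e^{C_0(r+1)}$. Hence the rich words
contribute at most $e^{2C_0(r+1)}\lambda(r')^m$ to the sum in
(\ref{lower}). Adding the two contributions, and taking the supremum over
$z$, proves the claim.
\hfill $\blacksquare$

\subsection{Passing to a usable radius} \label{radius_subsection}

To use (\ref{key}), we need $\lambda(r)$ to be much closer to $N$ than
$\lambda(r')$ is, although $r'$ is only slightly smaller than $r$.

For bounded $R$, inequality (\ref{decay}) follows from
$\|f\|_\op \leq \|f\|_1$ and Lemma \ref{count_lemma}(b). So we may assume
that $R$ is large. Put
$$
q\ :=\ \left\lfloor \sqrt{\frac{\log R}{\log\log R}} \right\rfloor,
\qquad J\ :=\ q^2.
$$
Then $q \geq 2$ and $J \log q \leq \frac12 \log R$, whence
\begin{equation} \label{qbound}
q^2\ \leq\ q^J\ \leq\ \sqrt{R}.
\end{equation}
Our goal is to show that $\log(N/\|f\|_2) = O(R/q)$.

With $\rho = (2c+1)R$ as in Lemma \ref{local_lemma}, let
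$$
r_j\ :=\ \rho\,(1 - j/J) \quad (0 \leq j \leq J), \qquad
s\ :=\ 4\rho/q, \qquad b\ :=\ 1 + \log K.
$$
For $j < J$ we have $0 < r_j \leq \rho$, and so
$s^2/(8r_j) \geq 2\rho/J \geq \rho/J + 1$ by (\ref{qbound}). Thus Claim 1
applies with $r = r_j$ and $r' = r_{j+1}$.

Say that step $j$ is {\it good} if
$$
\lambda(r_j)\ \geq\ N \exp(-b q^j).
$$
Step $0$ is good, by Lemma \ref{local_lemma}. If step $J$ is good, then
since $r_J = 0$, the bounds (\ref{lambda0}) and (\ref{qbound}) give
$$
\log (N/\|f\|_2)\ \leq\ C_0 + b\sqrt{R}\ =\ O(R/q),
$$
as required.

Otherwise there is some $j < J$ such that step $j$ is good and step $j+1$
is not. Writing $E := bq^j$, we then have
$$
\lambda(r_j)\ \geq\ N e^{-E}, \qquad
\lambda(r_{j+1})\ <\ N e^{-qE}, \qquad 1\ \leq\ E\ \leq\ b\sqrt{R}.
$$
Substitute these into (\ref{key}) and divide by $N^m e^{-mE}$. For every
even $m \geq 2$ we get
\begin{equation} \label{almost}
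1\ \leq\ e^{C_0(s+1) + mE}\, \frac{\|f\|_2^2}{N^2}\ +\
e^{2C_0(\rho+1) - m(q-1)E}.
\end{equation}
Let $m$ be the least positive even integer with
$$
m(q-1)E\ \geq\ 2C_0(\rho+1) + 1.
$$
Then the last term of (\ref{almost}) is less than $1/2$, while
$$
mE\ \leq\ \frac{2C_0(\rho+1)+1}{q-1} + 2E\ =\ O(R/q + \sqrt{R})\ =\ O(R/q).
$$
Since also $s = O(R/q)$, we conclude that
$$
\frac{N^2}{\|f\|_2^2}\ \leq\ 2e^{C_0(s+1) + mE}\ =\ e^{O(R/q)}.
$$
This proves (\ref{decay}).

\subsection{From decay to $K$-theory} \label{k_subsection}

An {\it unconditional completion} of $\C\Gamma$ is its completion in a
submultiplicative norm for which $|f| \leq |f'|$ pointwise implies
$\|f\| \leq \|f'\|$. We rely on the following theorem of Lafforgue
\cite{lafforgue}; see also \cite{GJV, valette}.

\begin{theorem} \label{lafforgue_theorem}
Let $\Gamma$ be a countable group acting properly and isometrically on a
metric space that is uniformly locally finite, weakly geodesic and
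strongly bolic. Then for every unconditional completion $\cA$ of
$\C\Gamma$, the assembly map
$$
\mu_\cA\ :\ K^\Gamma_*(\underline{E}\Gamma)\ \longrightarrow\ K_*(\cA)
$$
is an isomorphism. If the norm of $\cA$ dominates $\|\cdot\|_\op$, and
$\iota : \cA \to C^*_r\Gamma$ is the resulting homomorphism, then
$\mu = \iota_* \circ \mu_\cA$.
\end{theorem}

\subsubsection{The geometric hypothesis}

It is well known that nets in CAT(0) spaces are strongly bolic. We recall
the verification in our setting, where $\Gamma$ is countable by Lemma
\ref{count_lemma}(b).

Take a maximal family of $\Gamma$-orbits in $X$ whose mutual distances
exceed $1$, and let $Z$ be their union. Every point of $X$ is within $2$
of $Z$, so $Z$ is weakly geodesic. A ball of radius $1/2$ meets at most
one of the orbits, and does so in boundedly many points by Lemma
\ref{count_lemma}(b). A ball of any fixed radius is covered by boundedly
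many balls of radius $1/2$, so $Z$ is uniformly locally finite. The action
on $Z$ is proper, again by Lemma \ref{count_lemma}(b).

Two conditions from \cite{KS} remain. Condition (B2) asks for approximate
midpoints that satisfy (\ref{cat0}) up to a bounded additive error in the
distance. Points of $Z$ within $2$ of the true midpoints will do.

The strong form of condition (B1) asks that, for each $r$, the quantity
$$
d(x,v) + d(y,u) - d(x,u) - d(y,v)
$$
be at most $o(1)$ as $d(x,u) + d(y,v) \to \infty$, uniformly over
quadruples with $d(x,y) + d(u,v) \leq r$. Put $a = d(x,u)$ and
$a' = d(y,v)$, so that $|a - a'| \leq r$. Let $t$ be the midpoint of $x$
and $v$. Applying (\ref{cat0}) to both terms on the right of
$d(y,u)^2 \leq 2d(y,t)^2 + 2d(u,t)^2$ gives
$$
d(x,v)^2 + d(y,u)^2\ \leq\ a^2 + a'^2 + r^2.
$$
Hence $(d(x,v) + d(y,u))^2 \leq (a+a')^2 + 3r^2$, and the quantity in
question is at most $3r^2/(2(a+a'))$. So Theorem \ref{lafforgue_theorem}
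applies to $\Gamma$.

\subsubsection{Comparing the two completions}

Let $\cA$ be the completion of $\C\Gamma$ in the norm
$$
\|f\|_\cA\ :=\ \big\|\, |f|\, \big\|_\op.
$$
The operator norm is monotone on nonnegative functions, and
$|f * f'| \leq |f| * |f'|$. So $\cA$ is a unital unconditional completion,
and $\|f\|_\cA \geq \|f\|_\op$. It remains to prove that $\iota_*$ is an
isomorphism. This follows from (\ref{decay}) by a spectral radius
criterion of Lafforgue \cite{lafforgue}, developed by Nica \cite{nica}.
We include the argument.
\bigskip

\noindent {\bf Claim 2.} Every matrix $a \in M_k(\C\Gamma)$ has the same
spectrum in $M_k(\cA)$ as in $M_k(C^*_r\Gamma)$.
\bigskip

\noindent {\bf Proof of the claim.} Suppose that the entries of $a$ are
supported on $\{|g| \leq R\}$. Then those of $a^n$ are supported on
$\{|g| \leq nR\}$. By (\ref{decay}), each entry $h$ of $a^n$ satisfies
$$
\|h\|_\cA\ \leq\ e^{o(n)} \|h\|_2\ \leq\ e^{o(n)} \|h\|_\op\ \leq\
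e^{o(n)} \|a^n\|_{M_k(C^*_r\Gamma)}
$$
as $n \to \infty$. Taking $n$th roots, we see that the spectral radius of
$a$ in $M_k(\cA)$ is at most its spectral radius in $M_k(C^*_r\Gamma)$.

Now suppose that $a$ is invertible in $M_k(C^*_r\Gamma)$. By density,
there is a matrix $a' \in M_k(\C\Gamma)$ such that $1 - aa'$ and $1 - a'a$
have norm less than $1$ there. Both then have spectral radius less than
$1$ in $M_k(\cA)$. So $aa'$ and $a'a$ are invertible in $M_k(\cA)$, and
hence so is $a$. The converse holds because $\iota$ is a unital
homomorphism. Applying this to $a - \zeta$, for $\zeta \in \C$, proves the
claim.
\hfill $\blacksquare$
\bigskip

Let $\Omega \subseteq \C$ be open. For a unital Banach algebra $B$, let
$U_k(B)$ be the set of matrices in $M_k(B)$ whose spectrum lies in
$\Omega$; this is an open set. By Claim 2, the sets $U_k(\cA)$ and
$U_k(C^*_r\Gamma)$ have the same intersection $U$ with the dense subspace
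$M_k(\C\Gamma)$.

In either of these two open sets, every path component meets $U$. Also,
two points of $U$ lie in the same component exactly when a polygonal path
in $U$ joins them, since any path can be approximated by a polygonal one
with vertices in $M_k(\C\Gamma)$. This criterion does not mention the
norm. Therefore $\iota$ induces a bijection
\begin{equation} \label{pi0}
\pi_0(U_k(\cA))\ \longrightarrow\ \pi_0(U_k(C^*_r\Gamma))
\end{equation}
for every $k$.

If $\Omega = \C \setminus \{0\}$, then $U_k(B) = GL_k(B)$, and (\ref{pi0})
shows that $\iota_*$ is an isomorphism on $K_1$.

Next take $\Omega = \{ {\rm Re}\, \zeta \neq 1/2 \}$. Let $\chi$ be $1$ on
the right half of $\Omega$ and $0$ on the left half. By the holomorphic
functional calculus, the homotopy $(1-t)a + t\chi(a)$ is a deformation
retraction of $U_k(B)$ onto the idempotents of $M_k(B)$. So (\ref{pi0})
shows that $\iota$ induces a bijection on homotopy classes of idempotents
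for every $k$, and hence an isomorphism on $K_0$.

Thus $\mu = \iota_* \circ \mu_\cA$ is an isomorphism, and Theorem
\ref{decay_theorem} is proved.

\subsection{Conclusion of the proof} \label{example_subsection}

Since admissibility passes to subgroups, Theorem \ref{main_theorem} will
follow once we give an admissible action for each of its three families.

In each case $X$ is a finite product of symmetric spaces of noncompact
type and Bruhat--Tits buildings over local fields. Such a space is proper
and CAT(0), and has a cocompact isometry group. Lang and Schlichenmaier
\cite{LS} proved that homogeneous Hadamard manifolds and Euclidean
buildings have finite Nagata dimension. Taking products of the covers
gives the same for $X$. So only the third condition of admissibility needs
to be checked.
\bigskip

{\it Uniform lattices.} The group $G_1 \times \cdots \times G_k$ acts
properly and cocompactly on the product of the associated spaces. A
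uniform lattice does so too, and is therefore admissible.
\bigskip

{\it Discrete $p$-adic groups.} Embed $GL_d(F)$ in $SL_{d+1}(F)$ by
$g \mapsto {\rm diag}(g,\det g^{-1})$, and let $X$ be the building of the
latter group. The finite subgroups of $GL_{d+1}(F)$ have bounded order.
Indeed, each is conjugate into $GL_{d+1}({\mathcal O}_F)$, which has a
torsion-free subgroup of finite index. The stabilizer in $\Gamma$ of a
vertex is discrete and compact, hence finite, and so has bounded order.

Given $z \in X$, let $v$ be a nearest vertex. If $d(z,gz) \leq 1$, then
$gv$ is one of boundedly many vertices near $v$. So there are boundedly
many such $g \in \Gamma$.
\bigskip

{\it Groups without unipotent elements.} Using the same embedding, we may
assume that $\Gamma \subseteq SL_{d+1}({\mathcal O}_\Sigma)$. Here
${\mathcal O}_\Sigma$ is the ring of $\Sigma$-integers of a number field
$F$, and $\Sigma$ is a finite set of places containing the archimedean
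ones. Let $X = \prod_{v \in \Sigma} X_v$, where $X_v$ is the symmetric
space or building of $SL_{d+1}(F_v)$.

Suppose that $g \in \Gamma$ moves some point of $X$ by at most $\eps$.
Then $|g^n| \leq |n|\eps + O_g(1)$ for $n \in \Z$. For $v \in \Sigma$ we
have $\log \|g^n\|_v = O(|g^n| + 1)$. By the spectral radius formula,
every eigenvalue $\alpha$ of $g$ satisfies
$|\log|\alpha|_{v'}| = O(\eps)$ at all places $v'$ above $\Sigma$. At all
other places $\alpha$ is a unit. So $\alpha$ has logarithmic height
$O(\eps)$, and degree at most $(d+1)[F:\Q]$.

Fix $\eps$ small enough in terms of the action. Then the theorems of
Northcott and Kronecker force every such $\alpha$ to be a root of unity.
A power of $g$ is therefore unipotent, and by our hypothesis $g$ has
finite order.

By Selberg's lemma, $\Gamma$ has a torsion-free subgroup $\Gamma_0$ of
finite index. If $g$ and $g'$ lie in the same left coset of $\Gamma_0$,
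and both move $z$ by at most $\eps/2$, then $g^{-1}g' \in \Gamma_0$ moves
$z$ by at most $\eps$. Hence $g = g'$. The action is thus admissible, with
$\eps_0 = \eps/2$ and $M_0 = [\Gamma:\Gamma_0]$.
\bigskip

This completes the proof of Theorem \ref{main_theorem}.

\section{Acknowledgements}

Besides the theme of composing and comparing with an a priori bound, as in
Borenstein and Croot, several earlier ideas enter
the proof. Playing a trace against a multiplicity is in the spirit of
Sarnak and Xue \cite{SX}. Fourth-moment counts of configurations appear in
the rank two arguments of \cite{RRS} and \cite{lafforgue_rd}. The link
between rapid decay and return probabilities, which is what (\ref{cap})
bounds, is discussed in \cite{CPS}. Lemma \ref{local_lemma} and the
$K$-theory of subsection \ref{k_subsection} are known, and are due to the
authors cited there. The new part is the proof of (\ref{decay}) through
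Claim 1 and the choice of radius.

\begin{thebibliography}{99}

\bibitem{BCH} P. Baum, A. Connes and N. Higson, {\it Classifying space for
proper actions and $K$-theory of group $C^*$-algebras}, Contemp. Math.
{\bf 167} (1994).

\bibitem{BC} E. Borenstein and E. Croot, {\it On rich lines in grids},
Discrete Comput. Geom. {\bf 43} (2010).

\bibitem{BH} M. Bridson and A. Haefliger, {\it Metric Spaces of
Non-Positive Curvature}, Springer, 1999.

\bibitem{chatterji} I. Chatterji, {\it Property (RD) for cocompact
lattices in a finite product of rank one Lie groups with some rank two Lie
groups}, Geom. Dedicata {\bf 96} (2003).

\bibitem{chatterji_survey} I. Chatterji, {\it Introduction to the rapid
decay property}, Contemp. Math. {\bf 691} (2017).

\bibitem{CPS} I. Chatterji, C. Pittet and L. Saloff-Coste, {\it Connected
Lie groups and property RD}, Duke Math. J. {\bf 137} (2007).

\bibitem{CTWY} X. Chen, R. Tessera, X. Wang and G. Yu, {\it Metric
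sparsification and operator norm localization}, Adv. Math. {\bf 218}
(2008).

\bibitem{GJV} M. P. Gomez Aparicio, P. Julg and A. Valette, {\it The
Baum--Connes conjecture: an extended survey}, in Advances in
Noncommutative Geometry, Springer, 2019.

\bibitem{haagerup} U. Haagerup, {\it An example of a non nuclear
$C^*$-algebra, which has the metric approximation property}, Invent. Math.
{\bf 50} (1979).

\bibitem{harpe} P. de la Harpe, {\it Groupes hyperboliques, alg\`ebres
d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris
{\bf 307} (1988).

\bibitem{HK} N. Higson and G. Kasparov, {\it $E$-theory and $KK$-theory
for groups which act properly and isometrically on Hilbert space}, Invent.
Math. {\bf 144} (2001).

\bibitem{jolissaint} P. Jolissaint, {\it Rapidly decreasing functions in
reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. {\bf 317}
(1990).

\bibitem{kasparov} G. Kasparov, {\it Equivariant $KK$-theory and the
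Novikov conjecture}, Invent. Math. {\bf 91} (1988).

\bibitem{KS} G. Kasparov and G. Skandalis, {\it Groups acting properly on
``bolic'' spaces and the Novikov conjecture}, Ann. of Math. {\bf 158}
(2003).

\bibitem{KPT} S. Kunnawalkam Elayavalli, G. Patchell and L. Teryoshin,
{\it Some remarks on decay in countable groups and amalgamated free
products}, preprint, 2025.

\bibitem{lafforgue_rd} V. Lafforgue, {\it A proof of property (RD) for
cocompact lattices of $SL(3,\R)$ and $SL(3,\C)$}, J. Lie Theory {\bf 10}
(2000).

\bibitem{lafforgue} V. Lafforgue, {\it $K$-th\'eorie bivariante pour les
alg\`ebres de Banach et conjecture de Baum--Connes}, Invent. Math.
{\bf 149} (2002).

\bibitem{LS} U. Lang and T. Schlichenmaier, {\it Nagata dimension,
quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not.
(2005), no. 58.

\bibitem{nica} B. Nica, {\it Relatively spectral morphisms and
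applications to $K$-theory}, J. Funct. Anal. {\bf 255} (2008).

\bibitem{perrone} M. Perrone, {\it Radial rapid decay property for
cocompact lattices}, J. Funct. Anal. {\bf 256} (2009).

\bibitem{RRS} J. Ramagge, G. Robertson and T. Steger, {\it A Haagerup
inequality for $\tilde A_1 \times \tilde A_1$ and $\tilde A_2$ buildings},
Geom. Funct. Anal. {\bf 8} (1998).

\bibitem{SX} P. Sarnak and X. Xue, {\it Bounds for multiplicities of
automorphic representations}, Duke Math. J. {\bf 64} (1991).

\bibitem{valette} A. Valette, {\it Introduction to the Baum--Connes
Conjecture}, Birkh\"auser, 2002.

\end{thebibliography}

\end{document}
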